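\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\la}{\triangleright}
\newcommand{\ra}{\triangleleft}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\head}[1]{\par\bigskip{\bf #1}}
\newcommand{\step}[1]{\par\medskip{\em #1}}
\newcommand{\sect}[2]{\par\bigskip\bigskip\setcounter{section}{#1}%
\setcounter{equation}{0}{\large\bf #1. #2}\par\bigskip}
\numberwithin{equation}{section}

\begin{document}

\title{\bf A convergence property for $q$-circular systems, \\
and the two ends of an amenable subalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
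\maketitle

\begin{abstract}
Let $M$ be the von Neumann algebra generated by a finite $q$-circular
system, where $q \in (-1,1)$ is arbitrary. We show that Wick products
satisfy an operator form of the convergence property of a hyperbolic
group acting on its boundary. We deduce that every diffuse amenable
subalgebra $A \subset M$ has {\em at most two ends}: the $A$-central
states of the $q$-Toeplitz algebra which are tracial on $M$ are all
carried by one projection, of dimension at most $2$ over $M$.

This has three consequences. The quasi-normalizer of $A$ generates an
amenable algebra. An irreducible hyperfinite subfactor lies in at most
three maximal amenable subalgebras. A selfadjoint polynomial with
absolutely continuous distribution lies in exactly one.

All the results also hold for the von Neumann algebra of any hyperbolic
group. For free group factors the three consequences follow from the
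random matrix solution of the Peterson--Thom conjecture; our proofs use
no matrices. We do not obtain the full Peterson--Thom property.
\end{abstract}

\sect{1}{Introduction and statement of the results}

The introduction has the following parts:

\medskip

1.1 Amenable subalgebras in the circular case.

1.2 $q$-circular systems and hyperbolic groups.

1.3 The convergence property.

1.4 The ends of an amenable subalgebra.

1.5 Quasi-normalizers.

1.6 Maximal amenable extensions.

\head{1.1 Amenable subalgebras in the circular case.}
Throughout, $(M,\tau)$ is a von Neumann algebra with a faithful normal
tracial state, ``subalgebra'' means unital von Neumann subalgebra, and
``amenable'' means injective.

A circular system with $s$ elements generates the free group factor
$L(F_{2s})$ \cite{V}. In this factor, a diffuse amenable subalgebra $A$
has amenable relative commutant \cite{O}, and its normalizer generates
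an amenable algebra \cite{OP}. Peterson and Thom \cite{PT} conjectured
that $A$ is moreover contained in a {\em unique} maximal amenable
subalgebra. Hayes \cite{H} reduced the conjecture to a statement on
Gaussian random matrices, and the proof was completed in \cite{BeC} and
\cite{BoC}.

Further consequences of the random matrix argument are drawn in
\cite{HJK}. One of them concerns the {\em quasi-normalizer} $QN_M(A)$,
which is the $*$-algebra of those $x \in M$ for which there exist
$x_1, \ldots , x_n \in M$ with
\[
Ax \subset \sum_i x_i A, \qquad xA \subset \sum_i A x_i .
\]
Namely, in a free group factor $QN_M(A)''$ is amenable whenever $A$ is
diffuse and amenable.

\head{1.2 $q$-circular systems and hyperbolic groups.}
Mingo and Nica \cite{MN} introduced $q$-circular systems, $-1<q<1$,
realized them on the $q$-Fock space of \cite{BS}, and constructed random
matrix models for them. In the vacuum representation, a $q$-circular
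system with $s$ elements generates the $q$-Gaussian algebra
$\Gamma_q(\R^{2s})$ of \cite{BKS} (see Section 2.2). It is natural to
ask how much of Section 1.1 survives the deformation.

For $|q|$ small, depending on $d$, the algebra $\Gamma_q(\R^d)$ is
isomorphic to $L(F_d)$ \cite{GS}. For general $q$, the statement on
normalizers was proved by Avsec \cite{Av}. The random matrix argument
does not carry over as it stands. It needs concentration of measure at
speed $N^2$ for matrices of size $N$, whereas the matrices of \cite{MN}
depend on only $O(\log^2 N)$ random signs.

The situation is similar for the von Neumann algebra $L(G)$ of a
hyperbolic group. Normalizers were treated in \cite{CS} and stable
normalizers in \cite{BHV}, but no matrix model is known in general. We
will handle both families of algebras through one property that they
share.

\head{1.3 The convergence property.}
We view $M$ both inside $B(L^2M)$ and inside $L^2M$, and write
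$Jx = x^*$. Inner products are linear in the first variable. For
$b,c \in B(L^2M)$ and $x \in L^2M$ we set
\[
b \la x := b(x), \qquad x \ra c := Jc^*J(x).
\]
These are a left and a right action, which extend the multiplications
by $M$. Juxtaposition, as in $bxc$, denotes the product of operators.

\head{1.3.1 Notations.}
A {\em grading} of $M$ is an orthogonal decomposition
$L^2M = \bigoplus_{n \geq 0} E_n$ into finite dimensional selfadjoint
subspaces $E_n \subset M$, such that $M_0 := \operatorname{span}
\bigcup_n E_n$ is a unital algebra, and such that for some $C,k$:
\begin{equation}\label{RD}
\|x\| \leq C(n+1)^k \|x\|_2, \qquad n \geq 0, \ x \in E_n .
\end{equation}
An operator $b$ has {\em bounded propagation} if there is $r$ with
$b(E_n) \subset \sum_{|m-n| \leq r} E_m$ for all $n$. A linear map
$\Phi$ from $M_0$ to a Banach space is {\em negligible} if there are $C$
and $\theta \in (0,1)$ such that
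$\|\Phi(x)\| \leq C\theta^n \|x\|_2$ for all $n$ and $x \in E_n$. A
negligible map extends to a compact operator on $L^2M$.

\head{1.3.2 Definition.}
We say that $M$ has the {\em convergence property} if it is given a
grading, and a $*$-algebra $\T_0$ of operators of bounded propagation
with $M_0 \subset \T_0 \subset B(L^2M)$, such that:

(C1) the norm closure $\T$ of $\T_0$ is nuclear;

(C2) for $b,c \in \T_0$, the map
$x \mapsto b \la (x \ra c) - (b \la x) \ra c \in L^2M$ is negligible;

(C3) for $b,c \in \T_0$, the map $\Delta_{b,c} : M_0 \to \T$ is
negligible, where
\begin{equation}\label{Delta}
\Delta_{b,c}(x) := bxc - (b \la x)\,c - b\,(x \ra c) + b \la (x \ra c).
\end{equation}

\medskip

Conditions like (C1) and (C2) are familiar from \cite{O}. The additional
information is in (C3). For a hyperbolic group it expresses the fact
that a long element $g$ moves every point close to $g$, except for the
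points close to $g^{-1}$; see Equation (\ref{kernel}).

\head{1.3.3 Proposition.}
The following algebras have the convergence property:

$1^o$ $\Gamma_q(\R^d)$, for every $q \in (-1,1)$ and every $d < \infty$;

$2^o$ $L(G)$, for every hyperbolic group $G$.

\head{1.4 The ends of an amenable subalgebra.}
From now until the end of the introduction, $M$ has the convergence
property.

Consider the representations of $\T$ whose restriction to $M_0$ extends
to a normal representation of $M$. Let $\N$ be the weak closure of $\T$
in the direct sum of all the cyclic ones. Then $M \subset \N$. Being a
direct summand of $\T^{**}$, the algebra $\N$ is injective, by (C1). For
a projection $r \in \N$ we denote
\[
\dim r := \dim_M \bigl( L^2(\N)\, r \bigr),
\]
the Murray--von Neumann dimension, with respect to $\tau$, of this left
$M$-module. A functional $\psi$ on $\N$ is {\em $A$-central} if
$\psi(ab) = \psi(ba)$ for $a \in A$, $b \in \N$.

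\head{1.4.1 Definition.}
Let $A \subset M$ be an amenable subalgebra. Its {\em limit projection}
$p_A \in \N$ is the supremum of the supports of the $A$-central normal
positive functionals on $\N$. Its {\em envelope} is
\[
P(A) := \{ x \in M \ | \ xp_A = p_Ax \}.
\]

Note that $A \subset Q$ implies $p_Q \leq p_A$. In the group case, a
point of the boundary gives a representation of $\T$ on $\ell^2(G)$,
which has dimension $1$ over $L(G)$. So $\dim p_A$ plays the role of the
number of limit points, or ends, of $A$. Our main theorem is the
following.

\head{1.4.2 Theorem.}
Let $A \subset M$ be a diffuse amenable subalgebra. Then
\[
1 \ \leq \ \dim p_A \ \leq \ 2 ,
\]
and $P(A)$ is an amenable subalgebra which contains $A$.

\head{1.4.3 Remarks.}
$1^o$ The subalgebra $A$ is arbitrary. It need not come from a subgroup,
and it need not contain any non-scalar element of $C^*(M_0)$.

$2^o$ The model for the theorem is the fact that an infinite amenable
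subgroup of a hyperbolic group has two limit points, together with its
version for equivalence relations \cite{Ad}. A related phenomenon is the
``duplicity'' of boundary realizations of free group representations
\cite{HKS}.

$3^o$ Several tools are borrowed. Central states on a boundary algebra
were used to study maximal amenability by Boutonnet and Carderi
\cite{BCa}. Passing to the bidual of such an algebra is an idea from
\cite{BIP} and \cite{DKP}. Condition (C3) is a relative of the Cotlar
identity for free Hilbert transforms of Mei and Ricard \cite{MR}, and it
gives an $L^4$ estimate in a similar way.

\head{1.5 Quasi-normalizers.}
The envelope is canonical, so it contains the normalizer. It contains
more than that.

\head{1.5.1 Theorem.}
If $A \subset M$ is diffuse and amenable, then $QN_M(A) \subset P(A)$.
In particular, $QN_M(A)''$ is amenable.

\medskip

This strengthens the strong solidity theorems of \cite{Av} (for
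$d<\infty$) and of \cite{CS} (for hyperbolic groups), and the proof does
not use weak amenability. To our knowledge, for the algebras of
Proposition 1.3.3 and non-abelian $A$, the statement was available only
in the cases which reduce to free group factors, through \cite{HJK}.

\head{1.6 Maximal amenable extensions.}
The next theorem is the Peterson--Thom property up to a finite
ambiguity. Its three algebras are the stabilizer of the pair of ends and
the stabilizers of the individual ends.

\head{1.6.1 Theorem.}
Let $A \subset M$ be diffuse and amenable, with $A' \cap M \subset A$.
There exist amenable subalgebras $P_0 = P(A)$, $P_1$, $P_2$, containing
$A$, with the following property. For every amenable subalgebra
$Q \supset A$ there are central projections $f_0,f_1,f_2$ of $A$ such
that
\[
f_0+f_1+f_2 = 1 \qquad \mbox{and} \qquad
f_iQf_i \subset P_i, \quad i = 0,1,2.
\]
In particular, a hyperfinite II$_1$ subfactor with trivial relative
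commutant is contained in at most three maximal amenable subalgebras.

\medskip

Under a regularity assumption on one element, the ambiguity disappears.
Nothing of that kind is assumed about $Q$.

\head{1.6.2 Theorem.}
Let $a = a^* \in M_0$ have absolutely continuous distribution, and let
$A = W^*(a)$. Then every amenable subalgebra $Q \subset M$ such that
$Q \cap A$ is diffuse is contained in $P(A)$. In particular, $a$ belongs
to exactly one maximal amenable subalgebra of $M$.

\head{1.6.3 Remarks.}
$1^o$ The closest earlier results concern particular subalgebras. The
generator subalgebra of $\Gamma_q(\R^d)$ is treated in \cite{PSW} for
small $|q|$. Subalgebras $L(H) \subset L(G)$ coming from subgroups are
treated in \cite{BCa} and, for amenable absorption, in \cite{ACFI}.

$2^o$ We do {\em not} prove that every diffuse amenable $A$ has a unique
maximal amenable extension. Theorem 1.4.2 gives this when
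$\dim p_A = 1$, since then $p_Q = p_A$ for every amenable
$Q \supset A$. The general statement would follow if one could exclude
$p_Q \neq p_A$, that is, an amenable algebra which fixes one end of $A$
and moves the other. We have not been able to do so.

\bigskip

Three sections follow. Proposition 1.3.3 is proved in Section 2, and
Theorem 1.4.2 in Section 3. The results of Sections 1.5 and 1.6 are
derived in Section 4.

\sect{2}{Combinatorics of Wick products, and the convergence property}

We first reduce (C2) and (C3) to generators.

\head{2.1 Lemma.}
Let $M$ be graded, and let $\T_0 \supset M_0$ be a $*$-algebra of
operators of bounded propagation. The set of pairs $(b,c)$ which satisfy
(C2) is closed under linear combinations and products in each variable.
If (C2) holds for all pairs, then the same is true for (C3), and (C3)
holds whenever $b$ or $c$ is in $M_0$.

\head{Proof.}
The first assertion is the Leibniz rule. Assume (C2), and denote
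\[
D_b(x) = bx - b \la x, \qquad
K_{b,c}(x) = (b \la x) \ra c - b \la (x \ra c).
\]
Then $\Delta_{b,c}(x) = D_b(x)c - D_b(x \ra c)$ and
$D_{bb'}(x) = bD_{b'}(x) + D_b(b' \la x)$. Hence
\begin{align*}
\Delta_{b,cc'}(x) &= \Delta_{b,c}(x)\,c' + \Delta_{b,c'}(x \ra c), \\
\Delta_{bb',c}(x) &= b\,\Delta_{b',c}(x) + \Delta_{b,c}(b' \la x)
 + D_b(K_{b',c}(x)).
\end{align*}
By (\ref{RD}) and bounded propagation, $K_{b',c}$ and
$D_b \circ K_{b',c}$ are negligible for the operator norm. This gives
the assertion on products. Finally, $\Delta_{b,c} = 0$ if $b \in M_0$,
and $\Delta_{b,c} = -K_{b,c}$ if $c \in M_0$. {\bf QED}

\head{2.2 Review of the $q$-Fock space.}
Let $e_1, \ldots , e_d$ be the standard basis of $\C^d$. We give
$E_n = (\C^d)^{\otimes n}$ the inner product
\[
\ip{\xi_1 \otimes \cdots \otimes \xi_n}
   {\eta_1 \otimes \cdots \otimes \eta_n}
= \sum_{\sigma \in S_n} q^{inv(\sigma)}
  \prod_{k=1}^n \ip{\xi_k}{\eta_{\sigma(k)}} .
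\]
On $\bigoplus_n E_n$ we have the bounded operators
$l_ix = e_i \otimes x$ and $r_ix = x \otimes e_i$. They satisfy
\begin{equation}\label{lr}
[l_i,r_j] = 0, \qquad [l_i^*,r_j] = \delta_{ij}q^n \ \mbox{ on } E_n .
\end{equation}
The algebra $M = \Gamma_q(\R^d)$ is generated by the $l_i + l_i^*$. The
vacuum-state is a faithful trace on it, $L^2M = \bigoplus_n E_n$, and
$Jl_iJ = r_i$. The space $M_0$ consists of the polynomials in the
generators. We use three known facts.

(a) ({\em Wick formula}, \cite{BKS}, Proposition 2.7.) As an operator,
\begin{equation}\label{wick}
e_{i_1} \otimes \cdots \otimes e_{i_n}
= \sum_{I \subset \{1, \ldots ,n\}} q^{\iota(I)}\, l_I \, l^*_{I^c}.
\end{equation}
Here $l_I = \prod_{k \in I} l_{i_k}$ and
$l^*_{I^c} = \prod_{k \notin I} l_{i_k}^*$, both products being taken in
increasing order of $k$, and $\iota(I)$ is the number of pairs $j<k$
with $j \notin I$, $k \in I$.

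(b) (\cite{B}.) The concatenation
$\mu_m : E_m \otimes E_{n-m} \to E_n$ has norm at most $C_q^{1/2}$,
where $C_q = \prod_{k \geq 1}(1-|q|^k)^{-1}$. Its adjoint sends
$e_{i_1} \otimes \cdots \otimes e_{i_n}$ to
$\sum_{|I|=m} q^{\iota(I)} e_I \otimes e_{I^c}$, where $e_I$ is the
subword indexed by $I$.

(c) (\cite{Ku}.) The algebra $C^*(l_1, \ldots ,l_d)$ is isomorphic to
the Cuntz--Toeplitz algebra. In particular it is nuclear.

\head{2.3 Proof} {\em of part $1^o$ in Proposition 1.3.3.}
Let $\T_0$ be the $*$-algebra generated by $l_1, \ldots , l_d$. For a
bounded operator $Y$ and $x \in E_n$, let $W(x;Y)$ be defined, linearly
in $x$, by inserting $Y$ between $l_I$ and $l_{I^c}^*$ in (\ref{wick}).
We claim that
\begin{equation}\label{insert}
\|W(x;Y)\| \leq C_q^{3/2}(n+1)\,\|Y\|\,\|x\|_2 .
\end{equation}
The argument is the one given in \cite{B} for $Y=1$. Write a Schmidt
decomposition $\mu_m^*x = \sum_k s_k\, \alpha_k \otimes \beta_k$, so
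that $0 \leq s_k \leq C_q^{1/2}\|x\|_2$. The terms with $|I|=m$ add up
to $\sum_k s_k\, l(\alpha_k)\,Y\,l(J\beta_k)^*$, where
$l(\alpha)\xi = \alpha \otimes \xi$. The rows $(l(\alpha_k))_k$ and
$(l(J\beta_k))_k$ are restrictions of concatenation maps, so their norms
are at most $C_q^{1/2}$. Summing over $m$ gives (\ref{insert}). The case
$Y=1$ is (\ref{RD}).

Condition (C1) is fact (c), and (C2) follows from (\ref{lr}) and Lemma
2.1. As an algebra, $\T_0$ is generated by $M_0$ and the $l_i$, and also
by $M_0$ and the $l_j^*$. So it suffices to check (C3) for $b = l_i$,
$c = l_j^*$. For $x \in E_n$ we have
\[
\Delta_{b,c}(x) = l_i\,x\,l_j^* - (e_i \otimes x)\,l_j^*
 - l_i\,(x \otimes e_j) + e_i \otimes x \otimes e_j .
\]
Expand the last term by (\ref{wick}), with positions numbered
$0, \ldots , n+1$. The subsets $I$ with $0 \in I$ contribute
$l_i(x \otimes e_j)$. Those with $n+1 \notin I$ contribute
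$(e_i \otimes x)l_j^*$. Those with both properties contribute
$l_ixl_j^*$. So only the subsets with $0 \notin I$ and $n+1 \in I$
survive. For these, with $I' = I \cap \{1, \ldots ,n\}$,
\[
\iota(I) = \iota(I') + |I'| + (n-|I'|) + 1 = \iota(I') + n+1.
\]
Therefore
\[
\Delta_{b,c}(x) = q^{n+1}\, W(x; l_jl_i^*),
\]
which is negligible by (\ref{insert}). {\bf QED}

\head{2.4 Proof} {\em of part $2^o$ in Proposition 1.3.3.}
Fix a word length on $G$, and let $E_n$ be spanned by the $\lambda_g$
with $|g|=n$. Then (\ref{RD}) is the rapid decay property of hyperbolic
groups \cite{dlH}. Denote $(g|h) = \frac12(|g|+|h|-|g^{-1}h|)$. Let
$\mathcal{F}$ be the set of functions $f$ on $G$ for which there are $C$
and $\theta<1$ with
\[
|f(g)-f(h)| \leq C\theta^{(g|h)}, \qquad g,h \in G.
\]
This is a translation invariant unital $*$-subalgebra of
$C(G \cup \partial G)$. It contains the finitely supported functions,
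and the distance functions of a visual metric on $G \cup \partial G$
(\cite{CDP}, Chapter 11). So it is dense.

Let $\T_0$ be spanned by the operators $f\lambda_g$ on $\ell^2(G)$, with
$f \in \mathcal{F}$. Then $\T$ is a quotient of
$C(G \cup \partial G) \rtimes G$, which is nuclear because the action is
amenable (\cite{BO}, Section 5.3). Condition (C2) follows from Lemma
2.1: multiplication operators commute, and $(gs|g) \geq |g|-|s|$.

It remains to check (C3) for $f,f' \in \mathcal{F}$. We have
$f \la \lambda_g = f(g)\lambda_g$ and
$\lambda_g \ra f' = f'(g^{-1})\lambda_g$. Hence
\begin{equation}\label{kernel}
\Delta_{f,f'}(\lambda_g)\,\delta_h
= \bigl( f(gh)-f(g) \bigr)\bigl( f'(h)-f'(g^{-1}) \bigr)\,\delta_{gh}.
\end{equation}
Since $(gh|g) + (h|g^{-1}) = |g|$, the coefficient is at most
$C\theta^{|g|}$ in absolute value. So for
$x = \sum x_g\lambda_g \in E_n$, the matrix of $\Delta_{f,f'}(x)$ is
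dominated entrywise by that of $C\theta^n \sum |x_g|\lambda_g$. Now
(\ref{RD}) gives (C3). {\bf QED}

\sect{3}{Dimension estimates leading to the two ends}

For the rest of the paper we fix an algebra $M$ with the convergence
property. The support of a normal positive functional $\psi$ on $\N$ is
denoted by $s(\psi)$. Its GNS space is $L^2(\N)s(\psi)$. Hence, for a
projection $f \in M$:
\begin{equation}\label{lower}
\psi|_M = \tau(f \, \cdot) \quad \Longrightarrow \quad
\dim s(\psi) \geq \tau(f).
\end{equation}
If $\dim r < \infty$, then the commutant of $M$ on $L^2(\N)r$ has a
canonical finite trace, and it contains the right action of $r\N r$. So
$r\N r$ is a finite algebra, with a faithful normal trace $\Tr$ which
agrees with $\dim$ on projections.

\head{3.1 Lemma.}
$1^o$ Let $\psi$ be a positive functional on $\T$ such that
$\psi(y^*y) \leq \tau(y^*y)$ for $y \in M_0$. Then $\psi$ and its GNS
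representation extend normally to $\N$.

$2^o$ For $b \in \T_0$, the set
$\{ b \la y \ | \ y \in M, \ \|y\| \leq 1 \}$ is bounded in $L^4(M)$.

\head{Proof.}
Let $b \in \T_0$ and $x \in M_0$. By (\ref{Delta}),
\[
b^*xb = (b^* \la x)\,b + b^*(x \ra b) - b^* \la (x \ra b)
+ \Delta_{b^*,b}(x).
\]
The Cauchy--Schwarz inequality gives $|\psi(b^*xb)| \leq C_b\|x\|_2$,
with $C_b$ independent of $\psi$. So a dense set of vectors in the GNS
space define normal functionals on $M$, which proves $1^o$.

For $2^o$, take for $\psi$ the vector functional of $y$, and put
$\xi = b \la y$. The same estimate reads
$|\tau(x\xi\xi^*)| \leq C_b\|x\|_2$. Hence $\|\xi\|_4^2 \leq C_b$.
{\bf QED}

\medskip

For a subalgebra $A \subset M$, we denote by $\St(A)$ the set of
$A$-central normal states of $\N$ whose restriction to $M$ is $\tau$.

\head{3.2 Lemma.}
Let $A \subset M$ be amenable. Then $\St(A)$ is non-empty, and $p_A$ is
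the supremum of the $s(\psi)$ with $\psi \in \St(A)$. Moreover, $p_A$
commutes with $A$ and with $A' \cap M$.

\head{Proof.}
The algebra $(JAJ)'$ is injective, so there is a conditional expectation
$\Phi$ from $B(L^2M)$ onto it. The state $b \mapsto \ip{\Phi(b)1}{1}$ is
$A$-central and extends $\tau$. Restrict it to $\T$, and let $\psi_0$ be
the normal extension to $\N$. The two states agree on the products $xb$
and $bx$ with $x \in M$, $b \in \T$, because both are
$\|\cdot\|_2$-continuous in $x$. Hence $\psi_0 \in \St(A)$.

Let $\psi$ be any $A$-central normal positive functional. The density
$h$ of $\psi|_M$ is affiliated with $A' \cap M$. Put
$f = 1_{[0,k]}(h)$ and $g = (1-hf/k)^{1/2}$. Then
$k^{-1}\psi(f \cdot f) + \psi_0(g \cdot g)$ is in $\St(A)$. Letting
$k \to \infty$ gives the second assertion. The last assertion holds
because the unitaries of $A$ and of $A' \cap M$ preserve $\St(A)$.
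{\bf QED}

\head{3.3 Notation.}
Fix a free ultrafilter $\omega$ on the positive integers; limits in $n$
are taken along $\omega$. A {\em null sequence} is a norm bounded
sequence $x = (x_n)$ in $M$ which tends weakly to $0$. Let $\K$ be the
closure of the space of null sequences in the Hilbert space ultrapower
of $L^2M$.

An $L^4$-bounded sequence can be approximated by norm bounded ones,
uniformly in $\|\cdot\|_2$. So by Lemma 3.1.$2^o$, the space $\K$ is
invariant under the actions $\la$ and $\ra$ of $\T$. These actions
commute on $\K$ by (C2), and they extend normally to $\N$ by Lemma
3.1.$1^o$. Thus {\em $\K$ is an $\N$-$\N$ bimodule}; we write its
operations as $b\xi c$. The elements of $M$ act by termwise
multiplication, since that action is normal and is the given one on
$M_0$.

If $\uu = (u_n)$ is a null sequence of unitaries and $y \in L^2M$, then
$y\uu = (yu_n)$ and $\uu y = (u_ny)$ are vectors of $\K$, of norm
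$\|y\|_2$.

For $\psi \in \St(A)$, let $(\HH,\eta)$ be the GNS representation. It
carries a right action of $A$, given by $(b\eta)a = ba\eta$, which
commutes with $\N$. We define $E_\psi(b) \in L^2M$ by
\[
\ip{E_\psi(b)}{y} = \psi(y^*b), \qquad y \in M, \ b \in \N .
\]
Thus $E_\psi(b)\eta$ is the projection of $b\eta$ onto
$\overline{M\eta} \cong L^2M$.

\medskip

The following identity is the main consequence of (C3).

\head{3.4 Lemma.}
Let $\psi \in \St(A)$, and let $\uu$ be a null sequence of unitaries of
$A$. For every null sequence $x$ and all $b,c \in \N$:
\begin{equation}\label{main}
\lim_n \, \ip{x_nc\eta}{bu_n\eta}
= \ip{x}{\ b\,(\uu E_\psi(c)^*) + (E_\psi(b)\uu)\,c^* - b\,\uu\,c^*}.
\end{equation}

\head{Proof.}
We have $\|bu_n\eta\| = \|b\eta\| \geq \|E_\psi(b)\|_2$. So both sides
are separately strongly continuous in $b$ and $c$ on bounded sets. By
Kaplansky's theorem we may assume that $b,c \in \T_0$ and $x_n \in M_0$.

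The left-hand side is $\lim_n \psi(u_n^*\,b^*x_nc)$. By (C3) we have
$\|\Delta_{b^*,c}(x_n)\| \to 0$, so we can replace $b^*x_nc$ by
\[
(b^* \la x_n)\,c + b^*(x_n \ra c) - b^* \la (x_n \ra c).
\]
For $y \in M$ we have
\begin{align*}
\psi(u_n^*yc) &= \ip{y}{u_nE_\psi(c)^*}, \\
\psi(u_n^*b^*y) &= \psi(b^*yu_n^*) = \ip{y}{E_\psi(b)u_n}, \\
\psi(u_n^*y) &= \ip{y}{u_n}.
\end{align*}
Applying these to the three terms gives (\ref{main}). {\bf QED}

\head{3.5 Lemma.}
Let $A$ be diffuse and abelian, and let $\uu$ be a null sequence of
unitaries of $A$. Set $\phi_+(b) = \ip{b\uu}{\uu}$ and
$\phi_-(b) = \ip{\uu b}{\uu} = \ip{b\uu^*}{\uu^*}$. Then
$\phi_\pm \in \St(A' \cap M)$, and
\[
p_A = s(\phi_+) \vee s(\phi_-).
\]
In particular, $p_A = p_B$ for every abelian subalgebra $B \supset A$.

\head{Proof.}
The first assertion holds because $y\uu = \uu y$ for $y \in A' \cap M$.
So $b := 1 - s(\phi_+) \vee s(\phi_-)$ commutes with $A$, and
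$b\uu = \uu b = 0$. Let $\psi \in \St(A)$, and apply (\ref{main}) with
$c=b$ and $x = \uu$. The left-hand side is $\psi(b)$ and the right-hand
side is $0$. The formula for $p_A$ now follows from Lemma 3.2. For the
last assertion, use the same sequence $\uu$ for $A$ and for $B$.
{\bf QED}

\head{3.6 Proposition.}
Let $A$ be a diffuse maximal abelian subalgebra of $M$. Then
$\dim (fp_A) \leq 2\tau(f)$ for every projection $f \in A$.

\head{Proof.}
Choose a null sequence $\uu$ of {\em selfadjoint} unitaries of $A$. Then
the two states of Lemma 3.5 coincide. We denote them by $\phi$, and we
put
\[
p = p_A = s(\phi), \qquad E = E_\phi, \qquad \Z = A' \cap p\N p .
\]
If $\psi \in \St(A)$ and $b \in \Z$, then $E_\psi(b)$ commutes with $A$,
and $|\psi(ab)| \leq \|a\|_1\|b\|$ for $a \in A$. Hence
$E_\psi(b) \in A$. We proceed in three steps.

\step{Step 1.} If $b \in \Z$ and $E(b)=0$, then $b^*b = E(b^*b)\,p$.

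\step{Proof of Step 1.}
Let $\psi \in \St(A)$, and apply (\ref{main}) with $c=b$, $x=\uu$. The
first two terms on the right vanish, because $\phi(ba) = 0$ for every
$a \in A$. We get
\[
\psi(b^*b) = -\ip{\uu}{b\uu b^*},
\]
which does not depend on $\psi$. So $w := b^*b - E(b^*b)p$ satisfies
$\psi(w) = 0$ for every $\psi \in \St(A)$.

Let $k \in \Z$ be a projection, let $g = (1-E(k))^{1/2} \in A$, and put
$\psi = \phi(k \cdot k) + \phi(g \cdot g)$. This functional is
$A$-central and agrees with $\tau$ on $A$. Since $A$ is maximal abelian,
it agrees with $\tau$ on $M$, so $\psi \in \St(A)$. As $E(w)=0$, we
obtain $\phi(kwk) = \psi(w) = 0$. Take for $k$ the supports of the
positive and negative parts of $w$. Since $\phi$ is faithful on $\Z$, it
follows that $w=0$.

\step{Step 2.}
Let $(\HH,\eta)$ be the GNS representation of $\phi$, and let
$\HH^o = \HH \ominus \overline{M\eta}$. Choose a basis $(\xi_j)$ of the
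left $M$-module $\HH^o$. This means that
$\HH^o = \bigoplus_j \overline{M\xi_j}$, and that
$\ip{y\xi_j}{\xi_j} = \tau(ye_j)$ for some projections $e_j \in M$. The
formula $V(c\eta) = \uu c^*$ defines an antilinear isometry
$V : \HH \to \K$. Define a normal weight on $\N$ by
\[
W(z) = \sum_j \ip{z\,V\xi_j}{V\xi_j}, \qquad z \in \N_+ .
\]
We have $W(z) = W(pzp)$, since $p\uu = \uu$. For a projection $f \in A$
we have $fV\xi = V(\xi f)$, and therefore
\begin{equation}\label{dimW}
W(f) = \sum_j \|\xi_jf\|^2 = \dim_M (\HH^of), \qquad
\dim(fp) = \tau(f) + W(f).
\end{equation}
We show that
\begin{equation}\label{bessel}
b \in \N, \ E(b) = 0 \quad \Longrightarrow \quad
W(b^*b) \leq \phi(b^*b).
\end{equation}

\step{Proof of Step 2.}
When $E(b)=0$, the right-hand side of (\ref{main}) is
$-\ip{x}{b\,V(c\eta - E(c)\eta)}$. The vectors $c\eta$ are dense in
$\HH$, so for every $\xi \in \HH^o$ and every null sequence $x$:
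\[
\lim_n \, \ip{x_n\xi}{bu_n\eta} = -\ip{x}{b\,V\xi}.
\]
Take finitely many null sequences $x^{(j)}$. The vectors
$x_n^{(j)}\xi_j$ are mutually orthogonal, of norm at most
$\|x_n^{(j)}\|_2$. Hence
\[
\Bigl| \sum_j \ip{x^{(j)}}{b\,V\xi_j} \Bigr|
= \lim_n \Bigl| \Bigl\langle \sum_j x_n^{(j)}\xi_j , \, bu_n\eta
  \Bigr\rangle \Bigr|
\leq \Bigl( \sum_j \|x^{(j)}\|_{\K}^2 \Bigr)^{1/2} \|b\eta\| .
\]
Null sequences are dense in $\K$, so
$\sum_j \|bV\xi_j\|^2 \leq \|b\eta\|^2$. This is (\ref{bessel}).

\step{Step 3.} We have $W \leq \tau$ on $A$. By (\ref{dimW}), this
proves the proposition.

\step{Proof of Step 3.}
Suppose not. Then there is a non-zero projection $e \in A$ such that
\begin{equation}\label{bad}
W(f) > \tau(f) \quad \mbox{for every non-zero } f \in (Ae)_+ .
\end{equation}
Let $b \in \Z e$ with $E(b)=0$. By Step 1, $b^*b = fp$ with
$f \in (Ae)_+$. By Step 2, $W(f) \leq \tau(f)$. So $f=0$ and $b=0$.
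Applying this to the elements $b - E(b)p$, we find that $\Z e = Aep$.

Now let $b \in \N e$ with $E(b)=0$. For every unitary $v \in A$ we have
$E(bv)=0$, so $W(v^*pb^*bpv) \leq \phi(b^*b)$ by Step 2. By the
Markov--Kakutani theorem, the weak$^*$ closed convex hull of the
elements $v^*pb^*bpv$ meets $\Z e$, say at $fp$ with $f \in (Ae)_+$. The
weight $W$ is lower semicontinuous and $\phi$ is $A$-central, so
\[
W(f) \leq \phi(b^*b) = \tau(f).
\]
By (\ref{bad}) we get $f=0$, that is, $b\eta = 0$.

The vectors $b\eta$ just considered are dense in $\HH^oe$. Indeed, given
$c \in \N$, choose projections $g_k \uparrow 1$ in $M$ with
$g_kE(c) \in M$, and take $b = (g_kc - g_kE(c))e$. Then
$b\eta \to (c\eta - E(c)\eta)e$. Hence $\HH^oe = 0$. By (\ref{dimW}),
$W(e)=0$, contradicting (\ref{bad}). {\bf QED}

\head{3.7 Proof} {\em of Theorem 1.4.2.}
Let $A_0$ be maximal abelian in $A$, and let $A_1 \supset A_0$ be
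maximal abelian in $M$. Both are diffuse, and
$p_A \leq p_{A_0} = p_{A_1}$ by Lemma 3.5. The centre of $A$ is
contained in $A_1$, so Proposition 3.6 gives
\begin{equation}\label{local}
\dim(fp_A) \leq 2\tau(f) \quad
\mbox{for every central projection } f \mbox{ of } A.
\end{equation}
In particular $\dim p_A \leq 2$. The bound $\dim p_A \geq 1$ and the
inclusion $A \subset P(A)$ follow from Lemma 3.2 and (\ref{lower}).

The algebra $p_A\N p_A$ is thus finite and injective, so all its von
Neumann subalgebras are injective. The normal homomorphism
$x \mapsto xp_A$ from $P(A)$ into it is one-to-one, because
$\psi(xp_A) = \tau(x)$ for $\psi \in \St(A)$. Hence $P(A)$ is amenable.
{\bf QED}

\sect{4}{Quasi-normalizers and amenable extensions}

For a subalgebra $A \subset M$, let $E_A$ be the trace preserving
expectation, $e_A$ the corresponding projection on $L^2M$, and $\Tr_A$
the canonical trace on $\langle M,e_A \rangle = (JAJ)'$. Let
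$\D(A) \subset L^2M$ be the closed span of the $A$-$A$ subbimodules which
have finite dimension as right $A$-modules. Every bounded $A$-$A$
bimodule map on $L^2M$ preserves both $\D(A)$ and $\D(A)^\perp$.

\head{4.1 Lemma.}
If $A$ is amenable and $x \in M \cap \D(A)$, then $(1-p_A)\,x\,p_A = 0$.

\head{Proof.}
Let $\psi \in \St(A)$, with GNS representation $(\HH,\eta)$, and let
$U : L^2M \to \HH$ be the $M$-$A$ bimodular isometry $y \mapsto y\eta$.
Let $F$ be the projection onto a subbimodule of finite right dimension.
Then $F \in A' \cap \langle M,e_A \rangle$ and $\Tr_A(F) < \infty$. So
\[
b \mapsto \Tr_A(FU^*bUF)
\]
is an $A$-central normal positive functional on $\N$. It vanishes at
$1-p_A$, which means that $(1-p_A)UF = 0$. It follows that
$(1-p_A)x\eta = 0$, that is, $(1-p_A)\,x\,s(\psi) = 0$. Now use Lemma
3.2. {\bf QED}

\head{4.2 Proof} {\em of Theorem 1.5.1.}
If $x \in QN_M(A)$, then both $x$ and $x^*$ are in $\D(A)$. By Lemma
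4.1, $x$ commutes with $p_A$. So $QN_M(A)''$ is a subalgebra of the
finite amenable algebra $P(A)$. {\bf QED}

\medskip

For a projection $r \in \N$ with $\dim r < \infty$, we define
$d_r \in L^1(M)_+$ by
\[
\tau(d_ry) = \Tr(ryr), \qquad y \in M .
\]
The map $r \mapsto d_r$ is additive, and $d_r$ commutes with every
selfadjoint element of $M$ which commutes with $r$. If $f \in M$ is a
projection commuting with $r$, then $d_{fr} = fd_r$. If $r$ dominates
the support of a state extending $\tau$, then $d_r$ has support $1$.

\head{4.3 Lemma.}
Let $A$ be diffuse and amenable, with $A' \cap M \subset A$, and let
$\Z = A' \cap p_A\N p_A$.

$1^o$ For every projection $r \in \Z$, the element $d_r$ is in the
centre of $A$, and its spectrum is contained in $\{0\} \cup [1,2]$.

$2^o$ If $r' \leq r$ are projections of $\Z$ and $d_r \leq 1$, then
$d_{r'}$ is a projection and $r' = d_{r'}r$.

$3^o$ The algebra $\Z$ is abelian.

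\head{Proof.}
$1^o$ The element $d_r$ is affiliated with $A' \cap M$, which is the
centre of $A$. By (\ref{local}), $d_r \leq 2$. Let $f$ be the spectral
projection of $d_r$ for $[\varepsilon,1-\varepsilon]$, and let
$g = fd_r^{-1/2}$. The functional $\Tr(rg \cdot gr)$ has support $fr$
and restricts to $\tau(f\,\cdot)$ on $M$. By (\ref{lower}),
$\tau(fd_r) = \dim(fr) \geq \tau(f)$. Hence $f=0$.

$2^o$ By $1^o$, $g = d_{r'}$ is a projection. The projections $(1-g)r'$
and $g(r-r')$ have dimension $0$, so $r' = gr$.

$3^o$ Otherwise there is a non-zero partial isometry $v \in \Z$ such
that $r = v^*v$ and $r' = vv^*$ are orthogonal. Then $d_r = d_{r'}$ and
$d_r + d_{r'} \leq 2$, so $f := d_r$ is a projection. Let $\eta$ be the
vector $r$ of $L^2(p_A\N p_A,\Tr) \subset L^2(\N)$. The map
$y \mapsto y\eta$ embeds the $M$-$A$ bimodule $L^2(M)f$ in $L^2(\N)r$.
It is onto, since both have dimension $\tau(f)$.

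The vector $v\eta$ commutes with $A$. So $v\eta = y\eta$, where $y$ is
affiliated with the centre of $A$. But $y\eta$ is in the range of $r$,
while $v\eta$ is a non-zero vector in the range of $r'$. This is a
contradiction. {\bf QED}

\head{4.4 Proof} {\em of Theorem 1.6.1.}
Consider the pairs of orthogonal projections $r_1,r_2 \in \Z$ for which
$d_{r_1} = d_{r_2}$ is a projection $e$. For such a pair
$r_1 + r_2 = ep_A$. By summing a maximal family with mutually orthogonal
$e$'s, we obtain a pair such that no non-zero pair lies under $1-e$. Put
\[
p_0 = p_A, \qquad p_i = r_i + (1-e)p_A \quad (i=1,2),
\]
and let $P_i$ be the commutant of $p_i$ in $M$. Since
$d_{p_i} \geq 1$, the map $x \mapsto xp_i$ embeds $P_i$ in the finite
injective algebra $p_i\N p_i$. So $P_i$ is amenable, and it contains
$A$.

Let $Q \supset A$ be amenable. Then $r := p_Q$ is in $\Z$, and
$d_r \geq 1$. On the support of $d_{p_A-r}$, both $d_r$ and $d_{p_A-r}$
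must equal $1$. By maximality this support lies under $e$, so
$(1-e)r = (1-e)p_A$. By Lemma 4.3 we have $rr_i = g_ir_i$, for central
projections $g_1,g_2$ of $A$ with $g_1 \vee g_2 = e$. Put
\[
f_1 = g_1(1-g_2), \qquad f_2 = g_2(1-g_1), \qquad f_0 = 1-f_1-f_2 .
\]
Then $f_ir = f_ip_i$ for $i=0,1,2$. The elements of $f_iQf_i$ commute
with $r$, hence with $p_i$. If $A$ is a factor, then one of the $f_i$ is
$1$, and $Q \subset P_i$. {\bf QED}

\head{4.5 Proof} {\em of Theorem 1.6.2.}
We denote $p = p_A$, $\D = \D(A)$ and $u_t = e^{ita}$. By the
Riemann--Lebesgue lemma, $u_t \to 0$ weakly as $t \to \pm\infty$. Call a
spectral projection $f$ of $a$ {\em tame} if the density of the
distribution of $a$ is bounded on the corresponding set. There are tame
projections increasing to $1$. The proof has five steps; the first is a
smoothness argument in the sense of Kato \cite{Ka}.

\step{Step 1.}
For $b \in \T_0$, the vectors $z_t = (b \la u_t)u_t^*$ converge in
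$L^2M$ as $t \to +\infty$, and also as $t \to -\infty$.

\step{Proof of Step 1.}
Let $\Pi_n$ be the projection onto $E_n$. For $y \in L^2M$ put
\[
\beta_n(y) = \sum_x \|E_A(x^*y)\|_2^2 ,
\]
where $x$ runs over an orthonormal basis of $E_n$. We first show that
\begin{equation}\label{beta}
\beta_n(y) \leq C^2(n+1)^{2k}\|y\|_2^2 .
\end{equation}
Replace $A$ by a finite dimensional subalgebra, with minimal projections
$g$. The sum becomes $\sum_g \|\Pi_n(yg)\|_2^2/\tau(g)$. By the dual form
of (\ref{RD}),
\[
\|\Pi_n(yg)\|_2 \leq C(n+1)^k\|yg\|_1
\leq C(n+1)^k\|yg\|_2\,\tau(g)^{1/2}.
\]
Summing over $g$ and letting the subalgebra increase gives (\ref{beta}).

For $\theta \in (0,1)$ put
$\|y\|_\theta^2 = \sum_n \theta^n\|\Pi_ny\|_2^2$ and
$\beta(y) = \sum_n \theta^n\beta_n(y)$. If $y = yf$ with $f$ tame, then
Plancherel's theorem, applied to the functions
$t \mapsto \tau(E_A(x^*y)u_t)$, gives
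\begin{equation}\label{kato}
\int_{\R} \|yu_t\|_\theta^2 \, dt \ \leq \ C_f\,\beta(y)
\ \leq \ C_{f,\theta}\,\|y\|_2^2 .
\end{equation}
The commutator of $b$ with right multiplication by $a$ is negligible and
has bounded propagation. So for a suitable $\theta$ and all
$y,y' \in L^2M$:
\begin{equation}\label{deriv}
\Bigl| \frac{d}{dt} \ip{b \la (yu_t)}{y'u_t} \Bigr|
\leq C_b\,\|yu_t\|_\theta\,\|y'u_t\|_\theta .
\end{equation}
Take $y=f$, integrate over an interval near $\pm\infty$, and take the
supremum over the unit vectors $y' = y'f$. By (\ref{kato}), the vectors
$(b \la (fu_t))u_t^*f$ converge as $t \to \pm\infty$. By Lemma
3.1.$2^o$ they approximate $z_t$, uniformly in $t$, as $f \uparrow 1$.

\step{Step 2.}
Let $\phi_\pm$ be the states of Lemma 3.5 for the sequence $(u_n)$, and
let $p_\pm = s(\phi_\pm)$. Their GNS representations can be realized as
representations $\pi_\pm$ of $\N$ on $L^2M$, which extend the left
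action of $M$ and commute with the right action of $A$. Moreover
$\phi_\pm = \Tr(p_\pm \cdot p_\pm)$, and there is a projection
$e \in A' \cap M$ such that
\begin{equation}\label{ends}
p_+p_- = p_-p_+ = ep, \qquad d_p = 2-e .
\end{equation}

\step{Proof of Step 2.}
For $b \in \T_0$, let $z_\pm$ be the limits found in Step 1. Then
$z_\pm = E_{\phi_\pm}(b)$ and $\phi_\pm(b^*b) = \|z_\pm\|_2^2$. So the
GNS vector of $\phi_\pm$ is cyclic for $M$. This gives $\pi_\pm$, and
shows that $\dim p_\pm = 1$. We also record that
\begin{equation}\label{pi}
\ip{\pi_\pm(b)y}{y} = \lim_{t \to \pm\infty} \ip{b \la (yu_t)}{yu_t},
\qquad b \in \T_0, \ y \in L^2M .
\end{equation}
Indeed, for $y \in M_0$ both sides equal $\phi_\pm(y^*by)$.

Let $A_1 \supset A$ be maximal abelian in $M$. By Lemma 3.5,
$p = p_{A_1} = p_+ \vee p_-$, and $p_\pm$ commute with $A_1$. Apply
Lemma 4.3 to $A_1$. It shows that $p_+$ and $p_-$ commute, that
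$d_{p_\pm} = 1$, and that $\Z p_\pm = A_1p_\pm$. The density of
$\phi_\pm$ with respect to $\Tr$ is affiliated with $A_1p_\pm$; since
$\phi_\pm$ extends $\tau$, it equals $p_\pm$. Finally, with
$e = d_{p_+p_-}$ we get $p_+p_- = ep_+ = ep_-$, which gives
(\ref{ends}).

\step{Step 3.}
The map $\Lambda(y) = (1-e)\,p\,y\,p$ extends from $M$ to a bounded
operator $L^2M \to L^2(p\N p,\Tr)$, which vanishes on $\D^\perp$.

\step{Proof of Step 3.}
Since $p \leq p_+ + p_-$, Step 2 gives
\[
\|\Lambda(y)\|_2^2 \leq \sum_{\sigma = \pm}
\|\pi_\sigma((1-e)p)\,y\|_2^2, \qquad y \in M .
\]
So $\Lambda$ is bounded, and it suffices to show that
$\pi_\sigma(p - p_+p_-)$ vanishes on $\D^\perp$. The projection
$\pi_\sigma(p)$ is an $A$-$A$ bimodule map, so it preserves $\D^\perp$.
We may therefore fix $y \in \D^\perp$ with $\pi_\sigma(p)y = y$. We have
to prove that $\psi := \ip{\pi_\sigma(\cdot)y}{y}$ vanishes at $1-p_+$
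and at $1-p_-$.

We treat $p_+$. Below, ``mean'' refers to
$\lim_{S \to +\infty} S^{-1}\int_0^S ds$; for $p_-$ one uses negative
$s$ instead.

Let $x \in M$. By the mean ergodic theorem, the mean of
$u_s^*xe_Ax^*u_s$ is a positive element of
$A' \cap \langle M,e_A \rangle$ of finite trace. Its range lies in $\D$.
Hence $\|E_A(x^*u_sy)\|_2^2$ has mean $0$, and by (\ref{beta}) so has
$\beta(u_sy)$. For $b \in \T_0$ and $f$ tame, the formulas
(\ref{kato}), (\ref{deriv}) and (\ref{pi}) give
\[
\bigl| \ip{\pi_\sigma(b)\,u_syf}{u_syf} - \ip{b \la (u_syf)}{u_syf} \bigr|
\leq C_bC_f\,\beta(u_sy).
\]
Letting $f \uparrow 1$, we conclude that
\begin{equation}\label{mean}
\bigl| \, \psi(u_s^*b^*bu_s) - \|b \la (u_sy)\|_2^2 \, \bigr|
\quad \mbox{has mean } 0, \qquad b \in \T_0 .
\end{equation}
Given $\delta>0$, choose $y_0 \in M_0$ with $\|y-y_0\|_2 < \delta$. By
(C2),
\begin{equation}\label{out}
\limsup_{s \to +\infty} \|b \la (u_sy)\|_2
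\leq \|y_0\|\,\phi_+(b^*b)^{1/2} + \delta\|b\| .
\end{equation}
On the other hand, $\psi$ is supported in the finite algebra $p\N p$. So
the mean $\overline{\psi}$ of the functionals $\psi(u_s^* \cdot u_s)$
exists in norm, and is normal. By (\ref{mean}),
$\overline{\psi}(b^*b)^{1/2}$ is at most the right-hand side of
(\ref{out}). By Kaplansky's theorem this extends to all $b \in \N$. Take
$b = 1-p_+$, which commutes with $A$. We get
$\psi(1-p_+) = \overline{\psi}(1-p_+) \leq \delta^2$, and $\delta$ is
arbitrary.

\step{Step 4.} We have $(1-e)\,\D\,e = 0$.

\step{Proof of Step 4.}
Otherwise $(1-e)L^2(M)e$ contains a non-zero $A$-$A$ subbimodule of
finite right dimension. Since $A$ is abelian, Popa's intertwining theorem
(\cite{P}, Theorem 2.1) then gives a non-zero partial isometry
$v \in (1-e)Me$ and a normal $*$-homomorphism $\vartheta : A \to A$ with
$xv = v\vartheta(x)$ for $x \in A$. Adding the map
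$x \mapsto x(1-\vartheta(1))$, we may assume that $\vartheta$ is unital.

The projection $vv^*$ commutes with $A$, and $v^*v$ commutes with the
diffuse algebra $\vartheta(A)$. By Lemmas 3.2 and 3.5, both commute with
$p$. Let $\mathbf{w} = (w_n)$ be a null sequence of selfadjoint
unitaries of $A$, and let $\mathbf{w}' = (\vartheta(w_n))$. In $\K$ we
have
\[
\mathbf{w}v = v\mathbf{w}' = vp\,\mathbf{w}' .
\]
By Lemma 3.5, the functional $b \mapsto \ip{b\mathbf{w}v}{\mathbf{w}v}$
has support $pvv^*$. So $pvv^* \leq vpv^*$, and the latter projection is
equivalent to $pv^*v$. Comparing dimensions by means of (\ref{ends}), we
obtain $2\tau(vv^*) \leq \tau(v^*v)$, which is absurd.

\step{Step 5.}
We now conclude. Let $Q$ be amenable, with $Q \cap A$ diffuse. By Lemma
3.5, $r := p_Q \leq p_{Q \cap A} = p$. For $x \in P(Q)$ and $y \in M$ we
have
\[
\ip{y}{(1-e)xd_r} = \Tr \bigl( r\,x^*(1-e)y\,r \bigr)
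= \Tr \bigl( x^*r\,\Lambda(y) \bigr).
\]
By Step 3, $(1-e)xd_r \in \D$. The element $d_r \leq 2$ has support $1$
and belongs to $Q' \cap M \subset P(Q)$. So $P(Q)d_r$ is
$\|\cdot\|_2$-dense in $P(Q)$, and therefore $(1-e)Q \subset \D$.

By Step 4, $(1-e)Qe = 0$. So $e$ commutes with $Q$, and hence with $r$.
For $x \in Q$, both $(1-e)x$ and its adjoint are in $\D$, so they
commute with $p$ by Lemma 4.1. Finally, (\ref{lower}) and (\ref{ends})
give
\[
\dim(er) \geq \tau(e) = \dim(ep).
\]
Thus $er = ep$, and $ex$ commutes with $p$ as well. Hence
$Q \subset P(A)$. Since $P(A)$ is amenable by Theorem 1.4.2, it is the
only maximal amenable subalgebra containing $a$. {\bf QED}

\end{document}
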